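\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
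\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}

\title{Flows on Calabi--Yau categories and their abelian factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend Calabi's theorem, the abelian part of the Beauville--Bogomolov decomposition, to Calabi--Yau categories. Given a connected $n$-Calabi--Yau admissible subcategory of the derived category of a smooth complex projective variety, we integrate its first Hochschild cohomology to families of bimodules. We show that these form an abelian variety with a non-degenerate commutator pairing. It follows that Hochschild cohomology splits off an exterior algebra, that $\dim HH^1\leq 2n$, and that every isotropic subvariety presents the category as a mapping torus. When $\dim HH^1=2n$, we prove that the abelian variety and its pairing determine the category.
\end{abstract}
\maketitle
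\tableofcontents

\section{Introduction}
\subsection{Motivation from complex geometry}
Let $X$ be a smooth complex projective variety of dimension $n$ with trivial canonical bundle. A theorem of Calabi and Matsushima \cite{calabi,matsushima} says that $\Aut^0(X)$ is an abelian variety and that it maps isogenously onto the Albanese variety. As a result, a finite \'etale cover of $X$ is a product $F\times A$, where $A$ is an abelian variety of dimension $h^1(\Om_X)$, and
\begin{equation}\label{eq:classical}
X\cong (F\times A)/\Gamma
\end{equation}
for a finite group $\Gamma$ acting on $A$ by translations. Thus $X$ is a mapping torus in several variables. In particular $h^1(\Om_X)\leq n$, with equality only for abelian varieties. This is the part of the Beauville--Bogomolov decomposition \cite{beauville} that produces the abelian factor.

Many Calabi--Yau categories are not derived categories of varieties \cite{kuznetsov}, and one would like to know whether they have the same structure. The classical proofs do not transfer. A category has no metric and no Albanese map. Its first Hochschild cohomology replaces $H^0(T_X)\oplus H^1(\Om_X)$, but the two summands have no separate meaning. Even the first assertion of the theorem has been available only in special cases. Hotchkiss and Perry need the identity component of the auto-equivalence group to be proper in order to define reduced Donaldson--Thomas invariants. They prove this for twisted Calabi--Yau varieties, and otherwise keep it as a hypothesis \cite[Theorem 1.6]{HP}.

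In this paper we prove Calabi's theorem for categories. The method comes from the work of Kartal \cite{kartal}, which builds on Seidel's categorical flux \cite{flux}. Kartal starts from a fiber and a monodromy and constructs a mapping torus category. He integrates a class in its $HH^1$ to a family of bimodules, a ``flow line'', and detects the monodromy by asking whether the flow closes up. He also controls these flows by conjugating group-like families with auto-equivalences. We use both devices in the opposite direction. We start from an arbitrary Calabi--Yau category, show that its flows form a compact group, and then construct the fiber from the flows.

\subsection{Categorical setting and the main theorems}
Let $\cC$ be a dg category over $\C$ and let $n\geq 1$. Consider the following conditions.
\begin{enumerate}[label=\textbf{C.\arabic*}]
\item\label{C1} $\cC$ is smooth and proper, $HH^i(\cC)=0$ for $i<0$, and $HH^0(\cC)=\C$.
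\item\label{C2} The Serre functor of $\cC$ is isomorphic to $[n]$ as a bimodule.
\item\label{C3} There are a smooth projective variety $X$ and functors $i:\cC\to D^b(X)$ and $r:D^b(X)\to\cC$ such that $r\circ i$ acts invertibly on $HH_*(\cC)$.
\end{enumerate}
\begin{exmp}
An admissible subcategory of $D^b(X)$ satisfies \ref{C3}, with $r$ the projection. Hence the three conditions hold for all connected Calabi--Yau categories in the sense of \cite{kuznetsov}. They also hold for twisted derived categories of varieties with trivial canonical bundle, since these are admissible in the derived categories of Severi--Brauer schemes.
\end{exmp}
Let $G=G_\cC$ be the identity component of the group scheme $\Aut(\cC)$ of auto-equivalences. Its dimension is $q:=\dim HH^1(\cC)$. Suppose that $G$ is an abelian variety. For $g,h\in G$, the morphisms from $h\circ g$ to $g\circ h$ form a line, and these lines form a line bundle $\fB$ on $G\times G$. It defines a homomorphism $\beta:G\to\hat G$ to the dual abelian variety, which we call \textbf{the commutator pairing}. An abelian subvariety $B\subset G$ is \textbf{isotropic} if $\fB$ is trivial on $B\times B$.

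\begin{thm}\label{thm:symplectic}
Assume $\cC$ satisfies \ref{C1}--\ref{C3}. Then $G$ is an abelian variety and $\beta$ is an isogeny.
\end{thm}
For $\cC=D^b(X)$ one has $G=\Aut^0(X)\times\Pic^0(X)$ by \cite{rouquier}, and this is the theorem of Calabi and Matsushima. The next result is the analogue of \eqref{eq:classical}. Superscripts denote equivariant categories.
\begin{thm}\label{thm:splitting}
Assume $\cC$ satisfies \ref{C1}--\ref{C3}.
\begin{enumerate}
\item There is an isomorphism of graded algebras $HH^*(\cC)\cong\Lambda^*HH^1(\cC)\otimes R'$ for some $R'$. In particular $q\leq 2n$.
\item Let $B\subset G$ be isotropic of dimension $d$. Then there are an abelian variety $A$ isogenous to $B$ and a smooth proper category $\cF$ with Serre functor $[n-d]$ such that
\[
\cC^H\simeq \cF\otimes D^b(A)\qquad\text{and}\qquad \cC\simeq(\cF\otimes D^b(A))^\Gamma .
\]
Here $H$ is a finite abelian group acting on $\cC$ through $B$, and $\Gamma$ is a finite subgroup of $A$ acting by lifts of translations.
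\item The category $\cC^{op}\otimes\cC$ always has such a decomposition with $A$ isogenous to $G$.
\end{enumerate}
\end{thm}
For a variety, one takes $B=\Pic^0(X)$, which has half the dimension of $G$. For a category there need not be an isotropic subvariety of this dimension. Indeed, Section \ref{sec:example} gives an example with $q=5$. This is the reason for passing to $\cC^{op}\otimes\cC$ in (3).

The categories with $q=2n$ are the analogues of abelian varieties, and they satisfy a Torelli theorem.
\begin{thm}\label{thm:torelli}
Assume $\cC$ and $\cC'$ satisfy \ref{C1}--\ref{C3} and have $q=2n$.
\begin{enumerate}
\item $\Fun(\cC,\cC)\simeq D^b(G,\alpha)$ for a Brauer class $\alpha$, and $\beta$ is an isomorphism.
\item $\cC$ is a twisted derived category of an abelian variety if and only if $G$ has an isotropic subvariety of dimension $n$.
\item Every isomorphism $(G_\cC,\fB_\cC)\cong(G_{\cC'},\fB_{\cC'})$ is induced by an equivalence $\cC\simeq\cC'$.
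\item There is an exact sequence $1\to\Z\times G\to\Aut(\cC)\to\Aut(G,\fB)\to 1$.
\end{enumerate}
\end{thm}
For derived categories of abelian varieties, the statements (1), (3) and (4) are due to Orlov \cite{orlov} and Polishchuk \cite{polishchuk}. Polishchuk also constructs twisted derived categories from Lagrangian subvarieties, and our proof of (2) follows his analogy with the Stone--von Neumann theorem. For recent work on the twisted case see \cite{lane,olsson}. All these results start from a variety. Theorem \ref{thm:torelli} assumes only the value of one Hochschild number, and it needs no $t$-structure, stability condition or point object.

\subsection{Sketch of the proof}
A family of objects has a deformation class, and applying the trace to it gives a one-form on the base. If $G$ contained $\mathbb G_a$ or $\mathbb G_m$, this form would be non-zero along the corresponding flow line by \ref{C2}, and it would extend to $\mathbb P^1$ by \ref{C3}. Hence $G$ is an abelian variety.

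The main step is the non-degeneracy of $\beta$. We regard the whole flow, parametrized by a finite cover $A$ of $G$, as a single auto-equivalence $J$ of $\cD=\cC\otimes D^b(A)$. An ample line bundle on $A$ gives a second auto-equivalence $L$. Both act on the $3q$-dimensional space $HH^1(\cD)$. Their coinvariants have dimension $q$, and their invariants have dimension $q+\dim\ker\beta$. On the other hand, complex conjugation and Serre duality give an invariant non-degenerate sesquilinear form on $HH^1(\cD)$. Therefore the two dimensions agree.

By Fourier duality, the flow along an isotropic subvariety makes $\cC$ linear over an abelian variety $Y$. Non-degeneracy says that the other flows cover all translations of $Y$, so they trivialize $\cC$ over a finite cover of $Y$. When $q=2n$, we average objects along an isotropic flow of dimension $n$ and obtain point objects. The equivalence in Theorem \ref{thm:torelli}(3) is such a point object in $\Fun(\cC,\cC')$.

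\subsection{Outline}
Section \ref{sec:families} reviews families, and constructs the complex conjugation. Sections \ref{sec:compact} and \ref{sec:nondeg} prove the two halves of Theorem \ref{thm:symplectic}. Theorem \ref{thm:splitting} is proved in Section \ref{sec:splitting}, and Theorem \ref{thm:torelli} in Section \ref{sec:torelli}. Section \ref{sec:example} contains the example with odd $q$.

\subsection{Applications and generalizations}
Theorem \ref{thm:symplectic} removes the properness hypothesis from \cite[Theorem 1.6]{HP}. In the terminology of that paper, we obtain the following.
\begin{cor}
Let $\cC$ be a connected CY3 category of geometric origin over $\C$. Let $\sigma$ be a stability condition over $\C$ with respect to a topological Mukai homomorphism, and let $v$ be a class without strictly semistable objects. If $M_\sigma(v)/\Aut^0(\cC)$ is Deligne--Mumford, then it is proper, and the reduced invariant $DT_\sigma(v)$ is defined.
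\end{cor}
The ambient variety in \cite{HP} is only assumed smooth and proper. Pulling back to a smooth projective birational model gives \ref{C3}.

We use \ref{C3} only to prove Theorem \ref{thm:symplectic}. Thus Theorems \ref{thm:splitting} and \ref{thm:torelli} hold for any category that satisfies \ref{C1}, \ref{C2} and the conclusion of that theorem. This may be useful for the noncommutative abelian surfaces of \cite[Example 3.20]{pertusi}, which are proposed there as candidates for categories that are not of geometric origin. We do not know whether \ref{C3} can be dropped. We also do not treat categories over a base, or the simply connected factors of the Beauville--Bogomolov decomposition.

\subsection*{Notational remarks}
Categories are $\C$-linear, pretriangulated and idempotent complete dg categories. Functors are given by bimodules, and tensor products are idempotent completed. For smooth proper categories, $\Fun(\cC,\cC')\simeq\cC^{op}\otimes\cC'$, every functor $M$ has a left adjoint $M^L$ and a right adjoint, and the Krull--Schmidt theorem holds. We write $\Hom^*$ for the graded space of all $\Ext$ groups. Hochschild homology is graded so that $HH^k$ maps $HH_j$ to $HH_{j-k}$. All operations on sheaves are derived. The dual of a homomorphism $f$ of abelian varieties is $\hat f$.

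\section{Families of auto-equivalences}\label{sec:families}
\subsection{Reminder on families}
Let $\cD$ be smooth and proper and let $S$ be a smooth variety. A \emph{family} of objects of $\cD$ over $S$ is an object of $\cD\otimes D^b(S)$. Morphisms between two families form a perfect complex $\mathcal Hom_S$ on $S$, compatibly with base change. Proper push-forward of families satisfies flat base change and the projection formula. We denote push-forward along a projective factor $S$ by $\int_S$. A family of functors $\cC\to\cC'$ is the same as an $S$-linear functor $\cC\otimes D^b(S)\to\cC'\otimes D^b(S)$. For linear categories and their base change, see \cite{perryhpd}.

A family $E$ has a \emph{deformation class}
\[
Def(E)\in H^1(S,\mathcal Hom_S(E,E)\otimes\Omega^1_S),
\]
namely its Atiyah class along $S$; see \cite{flux,kartal}. Its value $Def_v(E)\in\Ext^1(E_s,E_s)$ on $v\in T_sS$ classifies the first order deformation of $E_s$ in the direction $v$.

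Call an object $E$ \emph{simple} if $\Ext^{<0}(E,E)=0$ and $\Hom(E,E)=\C$. We use the following results of To\"en and Vaqui\'e \cite[Section 3]{TV}; see also \cite[Section 8]{HP}. The simple objects of $\cD$ form a $\mathbb G_m$-gerbe over an algebraic space that is locally of finite type, and its tangent space at $E$ is $\Ext^1(E,E)$. If $\cC$ satisfies \ref{C1}, the auto-equivalences form an open substack $\mathcal Aut(\cC)$ of the simple objects of $\Fun(\cC,\cC)$. It is a $\mathbb G_m$-gerbe over a group scheme $\Aut(\cC)$ with Lie algebra $HH^1(\cC)$, and the adjoint action is the natural action on $HH^1(\cC)$.

Two consequences will be used repeatedly. First, two families of auto-equivalences over $S$ that are isomorphic at every point differ by a line bundle on $S$. Second, $G$ carries a twisted universal family. There is a class $\alpha\in Br(G)$ such that this family defines a functor
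\begin{equation}\label{eq:Phi}
\Phi:D^b(G,\alpha)\to\Fun(\cC,\cC),\qquad \Phi(\Om_g)=g,
\end{equation}
and a map $f:S\to G$ is induced by a family $J$ exactly when $f^*\alpha=0$. In that case $J$ trivializes $f^*\alpha$, and $\Phi(f_*N)=\int_SJ\otimes N$ when $S$ is projective.

By the K\"unneth formulas, the conditions \ref{C1}--\ref{C3} pass to opposite categories and tensor products, and Calabi--Yau dimensions add.
\begin{lem}\label{lem:kunneth}
Let $\cC$ and $\cC'$ satisfy \ref{C1}. Then $G_\cC$ contains no non-trivial shift, and the map $G_\cC\times G_{\cC'}\to G_{\cC\otimes\cC'}$ is an isomorphism.
\end{lem}
\begin{proof}
Some \'etale cover of $G_\cC$ of finite type carries a family. Hence, for a fixed object $E\neq 0$, the spaces $\Hom^*(E,gE)$ lie in a range of degrees that is independent of $g\in G_\cC$. The powers of a non-trivial shift would violate this.

The derivative of the map in the lemma is the K\"unneth isomorphism, so it suffices to prove injectivity. Suppose $g\boxtimes g'\cong\id$, and choose $E\neq 0$ in $\cC'$. Composing with $(-)\boxtimes E$ and with $\id\otimes\RHom(E,-)$ gives
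\[
g\otimes\RHom(E,g'E)\cong\id\otimes\RHom(E,E).
\]
Since $g$ and $\id$ are indecomposable, $g$ is a shift, and so it is trivial. The same holds for $g'$.
\end{proof}
The next lemma is the criterion of Bondal and Orlov. We repeat Bridgeland's argument \cite{bridgeland}, because our target is not the derived category of a variety.
\begin{lem}\label{lem:BO}
Let $\cD$ satisfy \ref{C1} and \ref{C2}. Let $Y$ be smooth and projective of dimension $d$, and let $\Psi:D^b(Y,\alpha')\to\cD$ be given by a twisted family of simple objects $P_y$. Assume that $\Ext^k(P_y,P_{y'})=0$ unless $y=y'$ and $0\leq k\leq d$. Assume also that the deformation class $T_yY\to\Ext^1(P_y,P_y)$ is injective for all $y$. Then $\Psi$ is an equivalence.
\end{lem}
\begin{proof}
Put $Q=\Psi^L\Psi(\Om_y)$. Then $\Ext^k(Q,\Om_{y'})=\Ext^k(P_y,P_{y'})$, and the assumed vanishing implies that $Q$ is a sheaf supported at $y$ \cite[Lemma 7.2]{huybrechts}. The counit $Q\to\Om_y$ is non-zero. Let $N$ be its kernel. In the exact sequence
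\[
0\to\C\to\Hom(Q,\Om_y)\to\Hom(N,\Om_y)\to\Ext^1(\Om_y,\Om_y)\to\Ext^1(Q,\Om_y),
\]
the second term is $\C$, and the last map is the deformation class up to sign. Hence $N=0$. Skyscraper sheaves form a spanning class, so $\Psi$ is fully faithful. Its image is admissible. By \ref{C2} the image is then an orthogonal summand, and by \ref{C1} it is all of $\cD$.
\end{proof}
We also recall three facts about an action of a finite group $H$ on a category $\cC$ satisfying \ref{C1} and \ref{C2} \cite{BO,perrygroup}. The category $\cC^H$ is smooth and proper. It satisfies \ref{C2} if $H$ acts trivially on the line $HH_n(\cC)$. Finally,
\begin{equation}\label{eq:orbifold}
HH^*(\cC^H)\cong\Big(\bigoplus_{h\in H}\Hom^*(\id,h)\Big)^H .
\end{equation}

\subsection{Complex conjugation}
Let $X$ be smooth and projective. By \cite[Theorem 1.2]{MS} there are isomorphisms
\[
HH_j(D^b(X))\cong\bigoplus_{a-b=j}H^{a,b}(X)
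\]
under which a Fourier--Mukai functor acts by its cohomological transform. The functoriality used there agrees with the dg functoriality by \cite{ramadoss}, and every bimodule over $D^b(X)$ is given by a kernel \cite{toen}. Cohomological transforms are defined over $\mathbb Q$. Therefore every endofunctor of $D^b(X)$ commutes with complex conjugation.
\begin{lem}\label{lem:conj}
If $\cD$ satisfies \ref{C3}, there are antilinear bijections $c:HH_j(\cD)\to HH_{-j}(\cD)$ that commute with every endofunctor of $\cD$.
\end{lem}
\begin{proof}
On Hochschild homology, $i$ is injective and $r$ is surjective. So $\im(i)=\im(ir)$, and this subspace is stable under conjugation. Transport the conjugation to $HH_*(\cD)$ along $i$, and call it $c$. For an endofunctor $U$ of $\cD$, the operator $iUr$ commutes with conjugation. Hence $U\circ ri$ commutes with $c$. Taking $U=\id$ shows that $ri$ commutes with $c$. As $ri$ is invertible, $U$ does too.
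\end{proof}

\section{Compactness of the group of flows}\label{sec:compact}
For an object $E$ of a smooth proper category $\cD$, the inclusion of its endomorphisms into the Hochschild complex gives a map
\[
\sigma_E:\Ext^1(E,E)\to HH_{-1}(\cD).
\]
This is the semiregularity map. It is natural with respect to functors.
\begin{lem}\label{lem:rational}
Let $\cD$ be smooth and proper and satisfy \ref{C3}. Let $E$ be a family over an open subset $S\subset\mathbb P^1$. Then $\sigma(Def_v(E))=0$ for every tangent vector $v$ of $S$.
\end{lem}
\begin{proof}
Since $i$ is injective on Hochschild homology, we may replace $E$ by $i(E)\in D^b(X\times S)$. This complex extends to $X\times\mathbb P^1$, so we may assume that $S=\mathbb P^1$. The $S$-linear version of $\sigma$ is a morphism from $\mathcal Hom_S(E,E)$ to $HH_*(D^b(X))\otimes\Om_S$, compatible with base change. Applying it to $Def(E)$ gives an element of $H^0(\mathbb P^1,\Omega^1)\otimes HH_{-1}(D^b(X))$ whose value on $v$ is $\sigma(Def_v(E))$. This space is zero.
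\end{proof}
The following argument is a categorical version of Matsumura's \cite{matsumura}.
\begin{prop}\label{prop:abelian}
If $\cC$ satisfies \ref{C1}--\ref{C3}, then $G$ is an abelian variety.
\end{prop}
\begin{proof}
Put $\cE=\Fun(\cC,\cC)$. It satisfies \ref{C1}--\ref{C3}, with Serre functor $[2n]$. We claim that $\sigma_{\id}:HH^1(\cC)\to HH_{-1}(\cE)$ is injective. The linear dual of the Hochschild complex of $\cE$ is the complex of natural transformations from the identity to the Serre functor. Thus the transpose of $\sigma_{\id}$ is evaluation at the object $\id\in\cE$,
\[
HH^{2n-1}(\cE)\to\Ext^{2n-1}_\cE(\id,\id)=HH^{2n-1}(\cC).
\]
Every class in $HH^*(\cC)$ acts naturally on all functors $\cC\to\cC$ from the left. So this map is surjective, which proves the claim.

If $G$ is not an abelian variety, then by Chevalley's theorem it has a closed subgroup $S$ isomorphic to $\mathbb G_a$ or $\mathbb G_m$. Since $Br(S)=0$, the inclusion is induced by a family. Its deformation class at the identity spans the Lie algebra of $S$ inside $HH^1(\cC)$, so it is non-zero. By Lemma \ref{lem:rational} it lies in the kernel of $\sigma_{\id}$, a contradiction.
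\end{proof}
From now on we write the group law of $G$ additively.
\begin{defn}
A \textbf{flow} is a homomorphism $f:A\to G$ from an abelian variety, together with a family $J$ over $A$ that induces $f$.
\end{defn}
If $\alpha$ has order $m$, then it comes from $H^2(G,\mu_m)$, on which pull-back by $[m]$ acts as $m^2=0$. Hence for every homomorphism $f:A\to G$, the multiple $mf$ underlies a flow.

Let $J$ and $J'$ be families inducing maps $f:S\to G$ and $f':S'\to G$. Since $G$ is commutative, $J\circ J'$ and $J'\circ J$ differ by a line bundle on $S\times S'$. Automorphisms of $J$ and $J'$ are scalar functions, and they act trivially on this line bundle. By \'etale descent there is a line bundle $\fB$ on $G\times G$ such that
\begin{equation}\label{eq:comm}
J\circ J'\cong J'\circ J\otimes(f\times f')^*\fB
\end{equation}
for all such families. It is trivial on both axes, and exchanging the factors inverts it. Hence $\beta(g):=\fB|_{\{g\}\times G}$ defines a homomorphism $\beta:G\to\hat G$, and $\fB|_{G\times\{g\}}=-\beta(g)$.
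\begin{rk}\label{rk:fun}
By Lemma \ref{lem:kunneth}, the group of $\Fun(\cC,\cC')$ is $G_\cC\times G_{\cC'}$, acting by $M\mapsto g'\circ M\circ g^{-1}$. Its commutator bundle is $\fB_\cC^{-1}\boxtimes\fB_{\cC'}$. Therefore the graph of an isomorphism $(G_\cC,\fB_\cC)\cong(G_{\cC'},\fB_{\cC'})$ is isotropic.
\end{rk}

\section{Non-degeneracy of the commutator pairing}\label{sec:nondeg}
\subsection{An invariant form on $HH^1$}
\begin{lem}\label{lem:form}
Let $\cD$ satisfy \ref{C1}--\ref{C3}. Then $HH^1(\cD)$ has a non-degenerate sesquilinear form that is invariant under all auto-equivalences.
\end{lem}
\begin{proof}
Let $N$ be the Calabi--Yau dimension of $\cD$. By \ref{C2}, $HH_*(\cD)$ is a free $HH^*(\cD)$-module on one generator $\omega\in HH_N(\cD)$. Serre duality for the object $\id$ of $\Fun(\cD,\cD)$ shows that $HH^{2N}(\cD)$ is a line, and that the product $HH^1\times HH^{2N-1}\to HH^{2N}$ is perfect. Hence
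\[
HH^1(\cD)\times HH_{1-N}(\cD)\to HH_{-N}(\cD)=\C\cdot c(\omega)
\]
is perfect, where $c$ is as in Lemma \ref{lem:conj}. Define the form by
\begin{equation}\label{eq:form}
x\cdot c(y\cdot\omega)=\langle x,y\rangle\,c(\omega).
\end{equation}
It is non-degenerate, because $y\mapsto c(y\cdot\omega)$ is an antilinear bijection onto $HH_{1-N}(\cD)$. An auto-equivalence $U$ respects the module structure, commutes with $c$, and multiplies $\omega$ by some $\lambda\in\C^*$. Applying $U$ to \eqref{eq:form} gives $\bar\lambda\langle Ux,Uy\rangle=\bar\lambda\langle x,y\rangle$.
\end{proof}

\subsection{The flow as an auto-equivalence}\label{subsec:suspension}
Fix a flow $(f:A\to G,J)$ such that $f$ is an isogeny, and put $\cD=\cC\otimes D^b(A)$. The group of $D^b(A)$ is $A\times\hat A$, where $(a,P)$ acts by $t_a^*(-)\otimes P$. By Lemma \ref{lem:kunneth}, $G_\cD=A\times G\times\hat A$. Passing to Lie algebras, we write
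\[
HH^1(\cD)=V_1\oplus V_2\oplus V_3 .
\]
Each summand has dimension $q$, and $V_2=HH^1(\cC)$. The family $J$ is an auto-equivalence of $\cD$. So is the tensor product with an ample line bundle $L$ on $A$.
\begin{lem}\label{lem:adjoint}
These auto-equivalences act on $HH^1(\cD)$ as follows.
\begin{enumerate}
\item $\Ad_L-1$ vanishes on $V_2\oplus V_3$ and maps $V_1$ isomorphically onto $V_3$.
\item $\Ad_J-1$ vanishes on $V_3$, and it maps $V_2$ to $V_3$ by $-d(\hat f\beta)$. It maps $V_1$ into $V_2\oplus V_3$, with $V_2$-component $-df$.
\end{enumerate}
\end{lem}
\begin{proof}
We compute the conjugation action on $G_\cD$ and differentiate. The functor $L$ commutes with $G$ and $\hat A$. It conjugates $t_a^*$ to $t_a^*(-)\otimes L\otimes t_a^*L^{-1}$. The map $a\mapsto L\otimes t_a^*L^{-1}$ is an isogeny because $L$ is ample. This proves (1).

Since $J$ is $A$-linear, it commutes with $\hat A$. By \eqref{eq:comm}, it conjugates $(0,g,0)$ to $(0,g,-\hat f\beta(g))$. Finally,
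\[
J\circ t_a^*\circ J^{-1}=J\circ(t_a^*J)^{-1}\circ t_a^* .
\]
The family $J\circ(t_a^*J)^{-1}$ induces the constant map $-f(a)$. So it differs from the constant family by a line bundle on $A$. This line bundle varies algebraically with $a$ and is trivial for $a=0$, so it lies in $\hat A$. Thus $(a,0,0)$ is conjugated to an element of the form $(a,-f(a),*)$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:symplectic}]
By Proposition \ref{prop:abelian}, it remains to show that $d\beta$ is injective. The category $\cD$ satisfies \ref{C1}--\ref{C3}, so $HH^1(\cD)$ carries the form of Lemma \ref{lem:form}. For a subspace $W$, put $W^\perp=\{y:\langle W,y\rangle=0\}$. Any isometry $U$ satisfies $\im(U-1)^\perp=\ker(U-1)$. By Lemma \ref{lem:adjoint},
\begin{align*}
\ker(d\beta)\oplus V_3&=\ker(\Ad_J-1)\cap\ker(\Ad_L-1)\\
&=\big(\im(\Ad_J-1)+\im(\Ad_L-1)\big)^\perp=(V_2\oplus V_3)^\perp .
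\end{align*}
The last space has dimension $3q-2q=\dim V_3$. Hence $\ker(d\beta)=0$.
\end{proof}

\section{Splitting off an abelian variety}\label{sec:splitting}
In this section and the next, we use only \ref{C1}, \ref{C2} and the conclusion of Theorem \ref{thm:symplectic}.
\subsection{Hochschild cohomology}
Keep the notation of Section \ref{subsec:suspension}, and put $R=HH^*(\cC)$. By the K\"unneth formula, $HH^*(\cD)=R\otimes\Lambda^*(V_1\oplus V_3)$. Choose a basis $z_1,\dots,z_q$ of $V_2$. Lemma \ref{lem:adjoint} and Theorem \ref{thm:symplectic} give
\begin{equation}\label{eq:zy}
\Ad_J(z_k)=z_k+y_k,\qquad\text{where $y_1,\dots,y_q$ is a basis of $V_3$.}
\end{equation}
Given this, the argument is the usual one for torus actions on spaces; compare \cite{gottlieb}.
\begin{proof}[Proof of Theorem \ref{thm:splitting}(1)]
Let $\partial_k$ be the derivation of degree $-1$ of $HH^*(\cD)$ that vanishes on $R$ and $V_1$ and satisfies $\partial_k(y_l)=\delta_{kl}$. Restrict $\Ad_J^{-1}\circ\,\partial_k\circ\Ad_J$ to $R$, and compose with the algebra retraction $HH^*(\cD)\to R$. This gives derivations $D_k$ of $R$ with $D_k(z_l)=\delta_{kl}$.

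Since $R$ is graded commutative, $p(x)=x-z_1D_1(x)$ is an algebra endomorphism. It vanishes on $z_1R$ and is the identity modulo $z_1R$. So it defines a section $R/z_1R\to R$, and hence an algebra map $\Lambda^*(z_1)\otimes R/z_1R\to R$. This map is surjective, because $x=p(x)+z_1p(D_1x)$. The identity $D_1(z_1x)+z_1D_1(x)=x$ shows that the kernel of multiplication by $z_1$ is $z_1R$. So both sides have the same dimension, and the map is bijective.

The remaining $D_k$ descend to $R/z_1R$, and we conclude by induction. In particular $z_1\cdots z_q\neq 0$. As $R$ vanishes in degrees above $2n$, we get $q\leq 2n$.
\end{proof}

\subsection{Group-like flows}
Following \cite[Section 7]{kartal}, call a flow $(j:B'\to G,K)$ \emph{group-like} if
\begin{equation}\label{eq:grouplike}
p_1^*K\circ p_2^*K\cong\mu^*K
\end{equation}
on $B'\times B'$, where $\mu$ is the addition.
\begin{lem}\label{lem:grouplike}
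If $B\subset G$ is isotropic, there is a group-like flow $(j,K)$ such that $j$ is an isogeny onto $B$.
\end{lem}
\begin{proof}
Start from any flow $(j,K)$ such that $j:B'\to B$ is an isogeny. Then $p_1^*K\circ p_2^*K\cong\mu^*K\otimes N$ for a line bundle $N$. It is trivial on both axes, so it is biadditive by the theorem of the cube. It is symmetric because $B$ is isotropic. Hence its restriction $M$ to the diagonal satisfies
\[
\mu^*M\otimes p_1^*M^{-1}\otimes p_2^*M^{-1}\cong N^2 .
\]
Replacing $K$ by $[2]^*K$ replaces $N$ by $N^4$. Therefore $(2j,[2]^*K\otimes M^2)$ is group-like.
\end{proof}
Fix an isomorphism $K_0\cong\id$ and normalize \eqref{eq:grouplike} at the origin. Its failure to be associative is an invertible function on $(B')^3$ with value $1$ at the origin, so it is trivial. Thus $K$ is a homomorphism of group stacks $B'\to\mathcal Aut(\cC)$. There are no higher coherences to check, because $\mathcal Aut(\cC)$ is a $1$-stack. For the same reasons, group-like families that are isomorphic as families are isomorphic as homomorphisms.

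Such a homomorphism makes $\cC$ a module over $D^b(B')$ under convolution, where $N$ acts by $\int_{B'}K\otimes N$. Let $Y$ be the dual of $B'$. Let $\cP$ be the Poincar\'e bundle on $Y\times B'$, with fibers $P_b\in\Pic^0(Y)$. Mukai's equivalence \cite{mukai} identifies $D^b(B')$ under convolution with $D^b(Y)$ under tensor product. Its monoidal structure comes from the biextension structure of $\cP$. Hence a group-like flow makes $\cC$ a $Y$-linear category, on which $P_b$ acts as $K_b$.

\subsection{The mapping torus}
\begin{proof}[Proof of Theorem \ref{thm:splitting}(2) and (3)]
Choose $(j,K)$ as in Lemma \ref{lem:grouplike}, and regard $\cC$ as a $Y$-linear category. Since $\beta$ is an isogeny, $\hat\jmath\beta:G\to Y$ is surjective. By Poincar\'e reducibility, there is a flow $(f:A\to G,J)$ such that $u=\hat\jmath\beta f:A\to Y$ is an isogeny. By the definition of $\beta$, we have $(f\times j)^*\fB\cong(u\times 1)^*\cP$.

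The category $\cD=\cC\otimes D^b(A)$ is linear over $Y\times A$. This structure corresponds to the group-like family $K_b\boxtimes Q$, where $(b,Q)\in B'\times\hat A$. By \eqref{eq:comm}, there is an isomorphism of families over $B'\times\hat A$,
\[
J\circ(K_b\boxtimes Q)\circ J^{-1}\cong K_b\boxtimes(u^*P_b\otimes Q).
\]
The right hand side is the action of $s^*(P_b\boxtimes Q)$, where $s(y,a)=(y+u(a),a)$. Therefore $J$ is a linear equivalence from $\cD$ to the category $\cD$ on which $D^b(Y\times A)$ acts through $s^*$.

Now base change this equivalence to $\{0\}\times A$. The source becomes $\cF\otimes D^b(A)$, where $\cF$ is the fiber of $\cC$ over $0\in Y$. The target becomes the base change of $\cD$ to $s^{-1}(\{0\}\times A)$, which is the graph of $-u$. We obtain an $A$-linear equivalence
\begin{equation}\label{eq:trivialization}
\cF\otimes D^b(A)\simeq\cC\otimes_{D^b(Y)}D^b(A),
\end{equation}
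where the base change is along the isogeny $-u$.

Put $\Gamma=\ker(u)$. Galois descent along $A\to Y$ gives $\cC\simeq(\cF\otimes D^b(A))^\Gamma$. Next put $H=\ker(\hat u)\subset B'$. The direct image of $\Om_A$ is the algebra $\bigoplus_{b\in H}P_b$. So the right hand side of \eqref{eq:trivialization} is the category of modules over $\bigoplus_{b\in H}K_b$ in $\cC$, which is $\cC^H$.

The family $K$ acts on the line $HH_n(\cC)$ by a regular function on $B'$. This function is constant, so $H$ acts trivially on $HH_n(\cC)$. Hence $\cF\otimes D^b(A)\simeq\cC^H$ is smooth and proper with Serre functor $[n]$. The category $\cF$ is a retract of it, by $(-)\boxtimes\Om_A$ and restriction to the origin. So $\cF$ is smooth and proper. Composing $S_\cF\boxtimes[d]\cong[n]$ with the same two functors gives $S_\cF\cong[n-d]$. This proves (2).

For (3), apply (2) to $\Fun(\cC,\cC)$ and the diagonal of $G\times G$, which is isotropic by Remark \ref{rk:fun}.
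\end{proof}

\section{Categories with $q=2n$ and the proof of the Torelli theorem}\label{sec:torelli}
Throughout this section we assume $q=2n$ and write $\cE=\Fun(\cC,\cC)$. We fix a flow $(f:A\to G,J)$ such that $f$ is an isogeny.
\subsection{The flows generate all bimodules}
\begin{lem}\label{lem:orthogonal}
Let $U$ be an auto-equivalence that centralizes $G$ in $\Aut(\cC)$. If $\Hom^*(\id,U)\neq 0$, then $U$ is a shift.
\end{lem}
\begin{proof}
Put $M=\Hom^*(\id,U)$ and $\cD=\cC\otimes D^b(A)$. The family $J_aUJ_a^{-1}$ is isomorphic to $U$ at every point. So $J\circ(U\boxtimes\id)\circ J^{-1}\cong U\boxtimes P$ for a line bundle $P$ on $A$. The families $J_aJ_{a'}$ and $J_{a+a'}$ differ by a line bundle, so they conjugate $U$ in the same way. Hence $\mu^*P\cong P\boxtimes P$, that is, $P\in\hat A$.

Conjugation by $J$ and the K\"unneth formula give a bijection
\begin{equation}\label{eq:conjM}
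M\otimes HH^*(D^b(A))\to M\otimes\Ext^*_{A\times A}(\Om_\Delta,\Delta_*P).
\end{equation}
It is semilinear with respect to the automorphism $\Ad_J$ of $HH^*(\cD)$. If $P$ is non-trivial, then $H^*(A,P)=0$, so the target vanishes. Therefore $P$ is trivial.

Let $\theta=z_1\cdots z_{2n}\in HH^{2n}(\cC)$, and let $0\neq m\in M$. By \eqref{eq:zy}, the element $(m\otimes 1)\Ad_J(\theta)$ has the non-zero component $m\otimes y_1\cdots y_{2n}$. By \eqref{eq:conjM}, $\theta$ acts non-trivially on the source, and hence on $M$. Choose $x:\id\to U[k]$ with $x\theta\neq 0$. By Serre duality in $\cE$, there is $x':U[k]\to\id$ with $x'x\theta\neq 0$. Then $x'x$ is a non-zero scalar. So $\id$ is a summand of the indecomposable object $U[k]$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:torelli}(1)]
By Lemmas \ref{lem:orthogonal} and \ref{lem:kunneth}, distinct elements of $G$ are orthogonal in $\cE$. Each $g$ is simple, and $\Hom^*(g,g)\cong HH^*(\cC)$ lies in degrees $[0,\dim G]$. The deformation class $T_gG\to\Ext^1(g,g)$ is bijective. By Lemma \ref{lem:BO}, the functor $\Phi$ of \eqref{eq:Phi} is an equivalence.

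Suppose $\beta(z)=0$. Then conjugation by $z$ preserves the twisted universal family, so its composition with $\Phi$ is isomorphic to $\Phi$. Hence $(z,z)$ acts trivially on $\cE$, and $z=0$ by Remark \ref{rk:fun}.
\end{proof}

\subsection{Averaging along an isotropic flow}
Let $B\subset G$ be isotropic of dimension $n$. Choose a group-like flow $(j:B'\to G,K)$ as in Lemma \ref{lem:grouplike}, and define
\[
\Pi=\int_{B'}K=\Phi(j_*\Om_{B'})\in\cE .
\]
By \eqref{eq:grouplike} and a change of variables, $K\circ\Pi$ is the constant family $\Pi$ over $B'$.
\begin{lem}\label{lem:Pisimple}
The indecomposable summands of $\Pi$ are simple.
\end{lem}
\begin{proof}
Since $\Phi$ is an equivalence and $j_*\Om_{B'}$ is a twisted sheaf, $\Pi$ has no negative self-extensions. It remains to show that $\Hom(\Pi,\Pi)$ is semisimple. Let $T=\ker(j)$, and choose isomorphisms $K_\tau\cong\id$ for $\tau\in T$. With \eqref{eq:grouplike}, they give isomorphisms $t_\tau^*K\cong K$. These satisfy the descent condition up to a $2$-cocycle of $T$ with values in $\C^*$. Hence $\alpha$-twisted sheaves on $B=B'/T$ are sheaves on $B'$ with a projective $T$-linearization. Under this description, $j_*\Om_{B'}$ is $\Om_{B'}$ tensored with the projective regular representation. Its endomorphisms form a twisted group algebra of $T$, which is semisimple.
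\end{proof}
\begin{lem}\label{lem:sandwich}
For any $M\in\cE$, the object $\Pi\circ M\circ\Pi$ is a summand of a finite direct sum of shifts of objects $z\circ\Pi$ with $z\in G$.
\end{lem}
\begin{proof}
Since $f$ is finite and \'etale, every object of $D^b(G,\alpha)$ is a summand of a push-forward from $A$. So we may assume that $M=\int_AJ\otimes N$ with $N\in D^b(A)$. By \eqref{eq:comm}, we have the following isomorphisms of families over $A$:
\[
\Pi\circ J\circ\Pi\cong\int_{B'}(J\circ K\circ\Pi)\otimes(j\times f)^*\fB\cong(J\circ\Pi)\otimes\int_{B'}(j\times f)^*\fB .
\]
The bundle $(j\times f)^*\fB$ is the pull-back of $\cP$ along the smooth surjection $-\hat\jmath\beta f:A\to Y$. Let $Z$ be the kernel of this map. We have $\int_{B'}\cP\cong\Om_0[-n]$ by \cite[Section 13]{mumford}. Flat base change gives
\[
\Pi\circ M\circ\Pi\cong\int_Z\big((J\circ\Pi)\otimes N\big)|_Z\,[-n].
\]
The kernel of $\hat\jmath\beta$ has dimension $n$ and contains $B$. Hence $f$ maps each component $Z_0$ of $Z$ onto a coset $z+B$. Let $Z_0'\to Z_0$ be the finite \'etale cover obtained by pulling back $j:B'\to B$ along $f-z$. On $Z_0'$, the families $J$ and $z\circ K$ differ by a line bundle. So $J\circ\Pi$ becomes the constant family $z\circ\Pi$ tensored with a line bundle. The integral over $Z_0'$ is therefore a sum of shifts of $z\circ\Pi$, and the integral over $Z_0$ is a summand of it.
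\end{proof}
\begin{prop}\label{prop:point}
There is a simple object $P\in\cC$ such that $bP\cong P$ for all $b\in B$, and such that the objects $gP$ form a twisted family over $G/B$ satisfying the hypotheses of Lemma \ref{lem:BO}.
\end{prop}
\begin{proof}
For $E,E'\in\cC$, write $E\boxtimes E'^\vee\in\cE$ for the functor $\RHom(E',-)\otimes E$. Then
\[
\Pi\circ(E\boxtimes E'^\vee)\circ\Pi\cong\Pi E\boxtimes(\Pi^LE')^\vee .
\]
As $\Pi\neq 0$, we can choose $E$ and $E'$ such that $\Pi E$ and $\Pi^LE'$ are non-zero. Let $P$ and $P'$ be indecomposable summands of these two objects, and put $W=P\boxtimes P'^\vee$. For $g\in G$ we have
\begin{equation}\label{eq:WW}
\Hom^*(W,g\circ W)\cong\Hom^*(P,gP)\otimes\Hom^*(P',P')^{op}.
\end{equation}
The algebra $\Hom^*(P,P)$ is finite dimensional, and its degree zero part is local. Its non-invertible homogeneous elements are nilpotent, and they span an ideal of codimension one. An ideal spanned by nilpotent elements in a finite dimensional algebra is nilpotent, so $\Hom^*(P,P)$ is local. The same holds for $P'$. By \eqref{eq:WW} with $g=0$, $W$ is indecomposable.

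By Lemma \ref{lem:sandwich}, $W$ is a shift of a summand of some $z\circ\Pi$. So it is simple by Lemma \ref{lem:Pisimple}, and then $P$ is simple by \eqref{eq:WW}. By Serre duality, $\Hom^*(P,P)$ lies in degrees $[0,n]$.

The complexes $\Phi^{-1}(W)$ and $\Phi^{-1}(g\circ W)$ are supported on $z+B$ and $g+z+B$. Hence \eqref{eq:WW} shows that $\Hom^*(P,gP)=0$ for $g\notin B$. On the other hand, $b\circ\Pi\cong\Pi$ for $b\in B$. So $B$ permutes the finitely many isomorphism classes of indecomposable summands of $\Pi E$. As $B$ is divisible, it fixes each of them.

Thus the stabilizer of $P$ in the moduli space of simple objects is $B$. This also holds as schemes, since we are in characteristic zero. The orbit map therefore induces a monomorphism from $G/B$ to the moduli space, which is injective on tangent spaces. The pull-back of the twisted universal object is the required family.
\end{proof}

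\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{thm:torelli}(2)--(4)]
If $B$ is isotropic of dimension $n$, then Proposition \ref{prop:point} and Lemma \ref{lem:BO} give $\cC\simeq D^b(G/B,\alpha')$ for some Brauer class $\alpha'$. Conversely, if $\cC\simeq D^b(A',\alpha')$ for an abelian variety $A'$, then $\dim A'=n$ and $\Pic^0(A')\subset G$ is isotropic. This proves (2).

Let $\psi:(G,\fB)\to(G',\fB')$ be an isomorphism, where $G'=G_{\cC'}$. The category $\Fun(\cC,\cC')$ has Calabi--Yau dimension $2n$, and its group $G\times G'$ has dimension $4n$. By Remark \ref{rk:fun}, the graph $B_\psi$ is isotropic of dimension $2n$. Proposition \ref{prop:point} gives a functor $P:\cC\to\cC'$ such that
\begin{equation}\label{eq:intertwine}
\psi(g)\circ P\cong P\circ g\qquad\text{for all }g\in G.
\end{equation}
The subgroup $G\times 0$ maps isomorphically onto $(G\times G')/B_\psi$. Hence the twisted family $P\circ g$ over $G$ satisfies the hypotheses of Lemma \ref{lem:BO}. The functor it defines is $P\circ\Phi(-)$. It follows that
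\[
P\circ(-):\Fun(\cC,\cC)\to\Fun(\cC,\cC')
\]
is an equivalence. Its left adjoint is $P^L\circ(-)$, so the counit $P^L\circ P\to\id$ is invertible. Thus $P$ is fully faithful. As at the end of the proof of Lemma \ref{lem:BO}, it is an equivalence. By \eqref{eq:intertwine}, it induces $\psi$. This proves (3).

Part (3) also gives the surjectivity in (4). Let $U$ lie in the kernel. By (1), there is some $g\in G$ with $\Hom^*(g,U)\neq 0$. By Lemma \ref{lem:orthogonal}, $g^{-1}\circ U$ is a shift. The shifts meet $G$ trivially by Lemma \ref{lem:kunneth}, so the kernel is $\Z\times G$.
\end{proof}

\section{A mapping torus with an odd number of flows}\label{sec:example}
For a projective variety with trivial canonical bundle, $q=2h^1(\Om_X)$ is even. We show that this fails for categories, by using a monodromy that does not come from an automorphism. The construction is modeled on the asymmetric orbifolds of string theory \cite{NSV}.
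\begin{prop}
There is a category satisfying \ref{C1}--\ref{C3} with $n=4$ and $q=5$.
\end{prop}
\begin{proof}
Let $\zeta$ be a primitive cube root of unity, and let $(E,e)$ be the elliptic curve with complex multiplication by $\zeta$. Use $\Om(e)$ to identify $E$ with its dual. Let $\Psi$ be the Fourier--Mukai transform of $E$ followed by the tensor product with $\Om(e)$. Then $\Psi^3\cong[-1]$ by \cite[Theorem 3.13]{mukai}. The kernel of $\Psi$ is invariant under $\zeta$, so $\Psi$ commutes with $\zeta_*$.

On $G_{D^b(E)}=E\times E$, the functor $\Psi$ acts by an element of order three in $SL_2(\Z)$, and $\zeta_*$ acts by the scalar $\zeta$. Hence $\phi_0=\zeta_*\circ\Psi$ satisfies $\phi_0^3\cong[-1]$, and its eigenvalues on $HH^1(D^b(E))$ are $1$ and $\zeta^2$. On the line $HH_1(D^b(E))$ it acts by some $\lambda$ with $\lambda^3=-1$.

Put $\phi=\phi_0^{\boxtimes 3}[1]$, an auto-equivalence of $D^b(E^3)$. Then $\phi^3\cong\id$, and $\phi$ acts on $HH_3$ by $-\lambda^3=1$. Its invariants in $HH^1$ have dimension three. The obstruction to extending $\phi$ to an action of $\Z/3$ lies in $H^3(\Z/3,\C^*)$, and this group maps to zero in $H^3(\Z/9,\C^*)$. So $\phi$ generates an action of $\Gamma=\Z/9$.

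Let $\Gamma$ act on another elliptic curve $E'$ by a translation of order nine. Put $X=E^3\times E'$, and define
\[
\cC=\big(D^b(E^3)\otimes D^b(E')\big)^\Gamma .
\]
This category is smooth and proper with Serre functor $[4]$. The translations have no fixed points, so only the identity contributes to \eqref{eq:orbifold}. Therefore
\[
HH^*(\cC)\cong HH^*(D^b(E^3))^\phi\otimes HH^*(D^b(E')).
\]
This gives \ref{C1} and $q=3+2=5$.

Finally, let $i:\cC\to D^b(X)$ be the forgetful functor and let $r$ be induction. On Hochschild homology, $ir$ is nine times the projection onto the $\Gamma$-invariants. Since $\Gamma$ fixes $HH_4(D^b(X))$, these invariants have dimension
\[
\dim HH^*(D^b(X))^\Gamma=\dim HH^*(\cC)=\dim HH_*(\cC).
\]
Hence $i$ maps $HH_*(\cC)$ isomorphically onto the invariants, and $ri=9$ on $HH_*(\cC)$. This proves \ref{C3}.
\end{proof}

\end{document}
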